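\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Diffusion and mixing on the logarithmic time-scale]{Diffusion and mixing in fluid flow on the logarithmic time-scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit of the advection-diffusion equation on the optimal time-scale $|\ln\nu|$ for every incompressible $C^{1,\alpha}$ flow that is steady, time-periodic or statistically stationary, in any dimension. Neither hyperbolicity nor decay of correlations is assumed. The main step is a multiplicative ergodic theorem for the transport equation. There are three applications: (1) a steady or periodic flow dissipates every datum in time $O(|\ln\nu|)$ if and only if it has the Kolmogorov property; (2) for periodic flows on surfaces this is uniform over bounded sets of $L^p$, $p>2$, and there are $C^\infty$ examples on $\T^2$; (3) for planar flows, steady three-dimensional flows and nondegenerate random flows, the dissipation on this scale occurs exactly at Batchelor's time.
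\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$, with normalized volume $m$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(M)$, and $L^2_0$ for the functions of mean zero. Given a divergence free velocity field $u$, let $S_\nu(t,s)$ be the solution operator of
\begin{equation}\label{eq:ad}
\partial_t\theta+u\cdot\nabla\theta=\nu\Delta\theta .
\end{equation}
Let $\phi_{s,t}$ be the flow of $u$, so that $U(t,s)f=f\circ\phi_{s,t}^{-1}$ solves \eqref{eq:ad} with $\nu=0$. We omit $s$ when $s=0$. The flows that beat the diffusive time-scale $1/\nu$ are completely known.

\begin{theorem}[Constantin--Kiselev--Ryzhik--Zlato\v s \cite{CKRZ}]\label{thm:CKRZ}
Let $u$ be steady and Lipschitz. Then $S_\nu(\kappa/\nu)f\to0$ as $\nu\to0$ for all $\kappa>0$ and $f\in L^2_0$ if and only if $u\cdot\nabla$ has no nonconstant eigenfunction in $H^1$.
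\end{theorem}

Wei \cite{Wei} derived this from the following bound for m-accretive operators:
\begin{equation}\label{eq:wei}
\|e^{-tH}\|\le e^{-t\Psi(H)+\pi/2},\qquad \Psi(H)=\inf_{\omega\in\R,\ \|f\|=1}\|(H-i\omega)f\| .
\end{equation}
With the same bound he found continuous shear flows that dissipate nonzero streamwise modes in time $O(|\ln\nu|^\beta)$, $1<\beta<2$.

A Lipschitz flow cannot dissipate faster than on the time-scale $|\ln\nu|$; see \cite{BN,Se} for general lower bounds. Batchelor's theory \cite{Bat} predicts that a chaotic flow dissipates at the time $|\ln\nu|/(2\lambda)$, where $\lambda$ is the strongest rate of compression. The rigorous upper bounds rest on quantitative mixing. Exponential decay of correlations gives $O(|\ln\nu|^2)$ \cite{CDE,FI}. The optimal order is known for hyperbolic maps with noise \cite{FW,FNW}, for stochastically forced fluids \cite{BBP}, for a Lipschitz periodic flow on $\T^2$ \cite{ELM}, and for contact Anosov flows \cite{TZ}. To our knowledge, no counterpart of Theorem \ref{thm:CKRZ} was available on the optimal time-scale.

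In this paper we find the limit of \eqref{eq:ad} on that time-scale. Let $0<\alpha\le1$ and $u\in L^1_{\rm loc}([0,\infty);C^{1,\alpha})$. We assume throughout:
\begin{itemize}
\item[(H1)] For some $L$ we have $\int_s^t\|u(\tau)\|_{C^{1,\alpha}}d\tau\le L(t-s)+o(t)$ as $t\to\infty$, uniformly in $s\in[0,t]$.
\item[(H2)] Almost every $x$ is \emph{regular}: the singular values $\sigma_1\le\dots\le\sigma_d$ of $D\phi_t(x)$ have growth rates $\lambda_i(x)=\lim_{t\to\infty}t^{-1}\ln\sigma_i$.
\end{itemize}
By the ergodic theorems of Birkhoff and Kingman, both conditions hold for \emph{every} steady or time-periodic $u$. They also hold for almost every realization of a random field that is stationary in time, or under integer time shifts, and has $\E\int_0^1\|u\|_{C^{1,\alpha}}dt<\infty$.

For $\chi\ge0$ consider the equivalence classes
\[
W_\chi(x)=\Big\{y\in M:\ \limsup_{t\to\infty}\frac1t\ln\dist(\phi_tx,\phi_ty)<-\chi\Big\}.
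\]
Let $X_\chi$ be the space of $f\in L^2$ for which there is a set $\Omega$ of full measure such that $f(x)=f(y)$ whenever $x,y\in\Omega$ and $y\in W_\chi(x)$. This is the $L^2$ space of a $\sigma$-algebra, so the orthogonal projection $P_\chi$ onto it is a conditional expectation. The spaces $X_\chi$ increase with $\chi$ and equal $L^2$ for large $\chi$. Since $W_\chi=\bigcup_nW_{\chi+1/n}$, we have $X_\chi=\bigcap_nX_{\chi+1/n}$. Hence there is a bounded self-adjoint operator $\Lambda\ge0$ on $L^2$ with
\[
P_\chi=\mathbf 1_{[0,\chi]}(\Lambda).
\]
Our first result says that $\Lambda$ is the exponential rate at which transport creates frequencies. Put $\Pi_N=\mathbf 1_{[0,N]}(\sqrt{-\Delta})$.

\begin{theorem}\label{thm:MET}
Let $0\le\chi<\chi'$. As $t\to\infty$,
\begin{align}
\|(1-\Pi_{e^{\chi't}})U(t)f\|&\to0\qquad\text{if }f\in X_\chi,\label{eq:low}\\
\|\Pi_{e^{\chi t}}U(t)f\|&\to0\qquad\text{if }f\perp X_\chi.\label{eq:high}
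\end{align}
\end{theorem}

The main result of the paper is the following.

\begin{theorem}\label{thm:main}
Let $t_\nu/|\ln\nu|\to\kappa\in(0,\infty)$ as $\nu\to0$, and put $\chi=1/(2\kappa)$. Then for every $f\in L^2$ orthogonal to $\ker(\Lambda-\chi)$,
\[
\lim_{\nu\to0}\big\|S_\nu(t_\nu)f-U(t_\nu)P_\chi f\big\|=0 .
\]
\end{theorem}

The orthogonality condition is empty for all but countably many $\kappa$. Thus $P_\chi f$ is transported without loss, and the rest of $f$ is dissipated completely. We give three applications.

\smallskip
The first is the counterpart of Theorem \ref{thm:CKRZ}. Periodic fields are normalized to have period one, and steady fields are a special case. A measure preserving map has the \emph{Kolmogorov property} if every nontrivial finite partition has positive entropy rate. Such maps are mixing of all orders.

\begin{theorem}\label{thm:K}
Let $u$ be steady or time-periodic. The following are equivalent.
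\begin{itemize}
\item[(a)] For all $f\in L^2_0$ and $\eps>0$ there is $\kappa$ with $\liminf_{\nu\to0}\|S_\nu(\kappa|\ln\nu|)f\|\le\eps$.
\item[(b)] There is $\kappa$ such that $S_\nu(\kappa|\ln\nu|)f\to0$ as $\nu\to0$ for all $f\in L^2_0$.
\item[(c)] There is $\chi>0$ such that $\Pi_{e^{\chi t}}U(t)f\to0$ as $t\to\infty$ for all $f\in L^2_0$.
\item[(d)] The map $\phi_1$ has the Kolmogorov property.
\end{itemize}
\end{theorem}

Condition (c) says that every datum is mixed down to an exponentially small length. It imposes no rate on the decay of correlations. In particular, optimal dissipation implies mixing, which reverses the direction of the results in \cite{CDE,FI}. In terms of the resolvent we obtain the following.

\begin{corollary}\label{cor:res}
Let $u$ be steady and $H_\nu=u\cdot\nabla-\nu\Delta$ on $L^2_0$. If $\phi_1$ does not have the Kolmogorov property, then $\Psi(H_\nu)=o(1/|\ln\nu|)$. If $\Psi(H_\nu)\ge c/|\ln\nu|$ for some $c>0$ and all small $\nu$, then $\Lambda$ is invertible on $L^2_0$ and
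\[
\lim_{\nu\to0}\frac1{|\ln\nu|}\int_0^\infty\|S_\nu(t)f\|^2dt=\frac12\langle\Lambda^{-1}f,f\rangle,\qquad f\in L^2_0 .
\]
\end{corollary}

The integral is the mean variance of the stationary scalar driven by a white-in-time source with profile $f$. So the formula gives the constant in Batchelor's logarithmic law for this variance.

\smallskip
The second application is an estimate that is uniform in the datum.

\begin{theorem}\label{thm:unif}
Let $u$ be time-periodic and let $\phi_1$ have the Kolmogorov property. If $d\ge3$, assume also that almost everywhere no $\lambda_i$ vanishes. Then for all $p\in(2,\infty]$ and $\eps>0$ there is $\kappa$ such that, for all small $\nu$,
\begin{equation}\label{eq:unif}
\|S_\nu(\kappa|\ln\nu|)f\|\le\eps\|f\|_{L^p}\qquad\text{for all }f\in L^p\cap L^2_0 .
\end{equation}
In particular \eqref{eq:unif} holds for some $C^\infty$ time-periodic flow on $\T^2$.
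\end{theorem}

For periodic flows on surfaces, \eqref{eq:unif} is therefore equivalent to (a)--(d). The Lipschitz flow of \cite{ELM} satisfies \eqref{eq:unif} with $p=2$. We do not know whether a smooth periodic flow on $\T^2$ can reach this endpoint.

\smallskip
The third application concerns Batchelor's time. In general several exponents enter $\Lambda$, as one sees from a product of two flows. In the following cases only the strongest compression rate $\lambda=-\lambda_1$ does.

\begin{theorem}\label{thm:Bat}
Assume one of the following.
\begin{itemize}
\item[(i)] $d=2$.
\item[(ii)] $d=3$ and $u$ is steady.
\item[(iii)] $M=\T^d$, and the fields $u(n+\cdot)|_{[0,1)}$, $n\ge0$, are i.i.d.\ with $\E\int_0^1\|u\|_{C^{1,\alpha}}dt<\infty$. The $\lambda_i$ are nonrandom constants. For almost every $x$, no fixed hyperplane almost surely contains the space $V(x)$ of tangent vectors with exponent $\lambda_1$.
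\end{itemize}
Then $\Lambda=\lambda\,(1-P_0)$, almost surely in case {\rm(iii)}. Consequently, if $m\{2\kappa\lambda=1\}=0$, then for every $f\in L^2$,
\begin{equation}\label{eq:profile}
\lim_{\nu\to0}\|S_\nu(\kappa|\ln\nu|)f\|^2=\int_{\{2\kappa\lambda<1\}}|f|^2dm+\int_{\{2\kappa\lambda>1\}}|P_0f|^2dm .
\end{equation}
\end{theorem}

Cases (i) and (ii) allow chaotic and regular regions to coexist in any way.

\smallskip
Some related results and the sources of our methods should be mentioned. Exponential decay of correlations implies the Bernoulli property, and hence (d), by \cite{DKR}. Smooth steady Bernoulli flows exist on every closed manifold of dimension at least three \cite{HPT}, and an exponentially mixing one on $\T^3$ appears in \cite{JZ}. The papers \cite{CCW,CIRS} show how rates of mixing and of dissipation can differ outside our setting. The proof of \eqref{eq:high} adapts the Hopf argument for weak limits of Babillot and Coud\`ene \cite{Ba,Co}. Proposition \ref{prop:couple}, which gives \eqref{eq:low}, is a small-scale, finite-horizon relative of Pesin's local product structure and absolute continuity \cite{Pe,BP}; exponentially small scales are used in a similar spirit in \cite{DKR}. Lemma \ref{lem:slow} is akin to the logarithmic estimates of \cite{CD,Le}, and Lemma \ref{lem:window} uses the Lagrangian form of \eqref{eq:ad}, as in \cite{Th}.

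Below, the positive constants $C$ and $c$ do not depend on $\nu$ or $t$. In the proofs we take all functions real.

\section{Proof of the ergodic theorem for the transport equation}

We compute in a fixed finite atlas in which $m$ is Lebesgue measure and every ball of some fixed radius $r_*$ lies in a chart. By (H1) and Gronwall's inequality, after enlarging $L\ge1$,
\begin{equation}\label{eq:flow}
\|\phi_{s,t}^{\pm1}\|_{C^{1,\alpha}}\le e^{L(t-s)+o(t)},\qquad0\le s\le t .
\end{equation}

We use the deterministic form of Oseledets' theorem \cite[Proposition 1.3]{Ru}. It says that if $x$ is regular and \eqref{eq:flow} holds, then $T_xM$ has a basis $v_1,\dots,v_d$ such that, for $v=\sum c_iv_i\ne0$,
\[
\lim_{t\to\infty}t^{-1}\ln|D\phi_t(x)v|=\max\{\lambda_i(x):c_i\ne0\}.
\]
This limit is the \emph{exponent} of $v$. Let $v_i$ be any basis with exponents $\lambda_i$, and let $\mathsf C_t$ be the matrix with columns $e^{-\lambda_it}D\phi_t(x)v_i$. The columns have length $e^{o(t)}$. The determinant has constant modulus, because the flow preserves volume and so $\sum\lambda_i=0$. Therefore
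\begin{equation}\label{eq:frame}
D\phi_{s,t}(\phi_sx)=\mathsf C_t\,{\rm diag}(e^{\lambda_i(t-s)})\,\mathsf C_s^{-1},\qquad\sup_{s\le t}\|\mathsf C_s^{\pm1}\|=e^{o(t)} .
\end{equation}

The next proposition says that, for most pairs of particles that are close at time $t$, there is a third particle with the past of the first and the future of the second. The essential point is (2): the third particle is again typical.

\begin{proposition}\label{prop:couple}
Let $\chi\ge0$ and $\eps>0$. For every small enough $\gamma>0$ there is a Borel set $\Gamma$ with $m(\Gamma)>1-\eps$ such that the following holds for all large $t$. Put $\rho=e^{-(\chi+3\gamma)t}$ and
\[
\mathcal R=\{(x,x')\in\Gamma^2:\ \dist(\phi_tx,\phi_tx')\le\rho\}.
\]
There is a measure $\mu$ on triples $(x,x',x'')\in M^3$ such that:
\begin{itemize}
\item[(1)] the $(x,x')$-marginal of $\mu$ is $\rho^{-d}(m\otimes m)|_{\mathcal R}$;
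\item[(2)] the $x''$-marginal of $\mu$ is at most $Cm$, where $C$ depends only on $M$;
\item[(3)] $\mu$-almost everywhere, $\dist(x,x'')\le e^{-\gamma t}$ and $x''\in W_\chi(x')$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1. Linear estimates.}
A \emph{label} $\ell$ is a chart of the atlas together with a subset of its coordinates. Let $\pi_\ell$ be the map given by these coordinates, and $\xi_\ell$ the wedge product of the remaining coordinate vector fields. Thus $\xi_\ell$ spans the tangent spaces of the fibres of $\pi_\ell$, and $\pi_\ell$ pulls the Euclidean volume form back to $\pm\iota_{\xi_\ell}m$. There are finitely many labels. For every subspace of every $T_pM$ there is a \emph{transversal} label: its chart contains $B(p,r_*)$, and its fibre is complementary to the subspace with angle at least $c$. All choices below are made in a Borel way.

For regular $x$ let $E$ be the space of vectors with exponent less than $-\chi$, together with $0$. Choose a label $\ell^-(x)$ transversal to $E$, and let $G$ be the tangent space of its fibre. By adding vectors of $E$ to the $v_i$ outside $E$, we may assume that each $v_i$ lies in $E$ or in $G$. Let $\gamma$ be small. By Egorov's theorem there is $\Gamma$ with $m(\Gamma)>1-\eps$ on which no exponent lies in $(-\chi-2\gamma,-\chi)$ and \eqref{eq:frame} holds uniformly.

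Fix $\delta=1/q$, with $q$ an integer so large that
\begin{equation}\label{eq:delta}
10d(L+\chi+\gamma)\delta\le\alpha\gamma/2 .
\end{equation}
Put $t_j=j\delta t$ for $0\le j\le q$ and $t_{j+1}=(1+\delta)t_j$ for $j\ge q$, so that $t_q=t$. Set
\[
T_j=\max(t,t_j),\qquad s_j=t_{j+1}-t_j=\delta T_j,\qquad F_j=\phi_{t_j,t_{j+1}} .
\]
For large $t$, \eqref{eq:flow} gives $\|F_j^{\pm1}\|_{C^{1,\alpha}}\le e^{2Ls_j}$. For $x\in\Gamma$ write $x_j=\phi_{t_j}x$ and $A_j=DF_j(x_j)$, and let $E_j,G_j$ be the images of $E,G$ at time $t_j$. By \eqref{eq:frame},
\begin{equation}\label{eq:split}
\begin{gathered}
\|A_j|_{E_j}\|\le e^{-(\chi+2\gamma+o(1))s_j},\qquad\|(A_j|_{G_j})^{-1}\|\le e^{(\chi+o(1))s_j},\\
\angle(E_j,G_j)\ge e^{-o(1)s_j}.
\end{gathered}
\end{equation}
In this proof $o(1)$ tends to zero as $t\to\infty$, uniformly in $j$, in $x\in\Gamma$, and in the horizon $n$ that we now introduce.

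Fix $n>q$ and choose a label $\ell^+(x)$ transversal to $G_n$ at $x_n$. The tangent space of its fibre is the graph of a map $B_n:E_n\to G_n$ with $\|B_n\|\le C$. Its preimage at time $t_j$ is the graph of $B_j=A_j^{-1}B_{j+1}A_j|_{E_j}$, and $\|B_j\|\le C$ by \eqref{eq:split}. So these graphs also satisfy \eqref{eq:split}, and from now on we call \emph{them} $E_j$. We now have an invariant splitting $E_j\oplus G_j$, $0\le j\le n$, in which $G_0$ and $E_n$ are coordinate planes. The case $E=\{0\}$ is allowed; the disc $D^+$ below is then a point.

\smallskip
\emph{Step 2. Two discs through $x_q$.}
Transport the fibres and the multivector of $\ell^-(x)$ from time $0$ to time $t_j$ by the flow. This gives a $C^1$ foliation $\mathcal G^-_j$ near $x_j$ and a multivector field $\xi^-_j$ tangent to it. Define $\mathcal G_j^+$ and $\xi^+_j$ in the same way, starting from $\ell^+(x)$ at time $t_n$. Put
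\[
r_j=e^{-\gamma t-(\chi+\gamma)t_j}\le e^{-\gamma T_j},\qquad\eta_j=e^{-\alpha\gamma T_j/2}.
\]

Let $(z_j)$ be an orbit with $\dist(z_j,x_j)\le r_j$ for $0\le j\le q$. Then $\|DF_j(z_j)-A_j\|\le e^{2Ls_j}\eta_j^2$. In the exterior power of degree $\dim G$, let $Z_j$ be the span of the products having a factor in $E_j$. It is an invariant complement of the line through $\xi_j^-(x_j)$. By \eqref{eq:split}, the two projections have norm $e^{o(1)s_j}$, and the map induced by $A_j$ on $Z_j$ has norm at most
\[
e^{-\gamma s_j}\,|\xi^-_{j+1}(x_{j+1})|/|\xi^-_j(x_j)| .
\]
Write $\xi_j^-(z_j)=c_j(\xi_j^-(x_j)+\zeta_j)$ with $\zeta_j\in Z_j$, and let $e_j=|\zeta_j|/|\xi_j^-(x_j)|$. We have $c_0=1$ and $e_0=0$. If $e_j\le1$, then replacing $DF_j(z_j)$ by $A_j$ causes a relative error of at most $e^{5dLs_j}\eta_j^2\le\eta_j$ in each of the two components. Hence
\[
|c_{j+1}/c_j-1|\le\eta_j,\qquad e_{j+1}\le\tfrac12e_j+2\eta_j .
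\]
It follows that $e_j\le4\eta_j$ and $c_q=1+o(1)$. In particular the tangent space of $\mathcal G_j^-$ at $z_j$ is within $C\eta_j$ of $G_j$. By \eqref{eq:delta} and \eqref{eq:split}, $DF_j^{-1}$ therefore stretches vectors tangent to the leaf at $z_{j+1}$ by at most $e^{(\chi+\gamma/2)s_j}<r_j/r_{j+1}$.

By continuity along the path, every path of length at most $r_q$ that starts at $x_q$ and lies in a leaf of $\mathcal G_q^-$ consists of points whose orbits satisfy $\dist(z_j,x_j)\le r_j$ for $j\le q$.

The same argument applies to $\mathcal G^+$, with the maps $F_j^{-1}$ taken from $j=n-1$ down to $q$ and with $E$ and $G$ exchanged. In this direction the $\eta_j$ increase, and their sum is $o(1)$ uniformly in $n$. The map $DF_j$ multiplies lengths of tangent vectors of the leaves by at most $e^{-(\chi+3\gamma/2)s_j}<r_{j+1}/r_j$.

We conclude that the leaves of $\mathcal G_q^-$ and $\mathcal G_q^+$ through $x_q$ contain discs $D^-(x)$ and $D^+(x)$. They are graphs of slope at most $C\eta_q$ over balls of radius $cr_q$ in $G_q$ and $E_q$ respectively. Moreover
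\begin{equation}\label{eq:xi}
|\xi_q^\pm(z)|=(1+o(1))|\xi_q^\pm(x_q)|\qquad\text{for }z\in D^\pm(x).
\end{equation}
The orbit with $z_q=z$ satisfies $\dist(z_j,x_j)\le r_j$ for $0\le j\le q$ if $z\in D^-(x)$, and for $q\le j\le n$ if $z\in D^+(x)$.

\smallskip
\emph{Step 3. Exchanging the futures.}
Let $(x,x')\in\mathcal R$, $y=x_q$ and $y'=x'_q$. We put primes on the objects attached to $x'$. Let $p_E,p_G$ be the projections of the splitting $E_q\oplus G_q$, whose norms are $e^{o(t)}$. We have $\|A_q-A_q'\|\le e^{2L\delta t}\rho^\alpha$. So a unit vector $v\in E'_q$ satisfies $|A_qv|\le e^{-(\chi+2\gamma+o(1))\delta t}$, and \eqref{eq:split} gives $|p_Gv|\le e^{-(2\gamma+o(1))\delta t}$. Using $A_{q-1}^{-1}$ instead, we get the same bound on $|p_Ev|$ for unit vectors $v\in G_q'$.

Thus the two splittings have the same dimensions. The tangent spaces of $D^-(x),D^-(x')$ are within $e^{-\gamma\delta t}$ of $G_q$, and those of $D^+(x),D^+(x')$ are within $e^{-\gamma\delta t}$ of $E_q$. Since $\rho=e^{-\gamma t}r_q$, there are unique points
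\[
z\in D^-(x)\cap D^+(x'),\qquad z'\in D^-(x')\cap D^+(x).
\]
Up to errors of size $\rho e^{-\gamma\delta t+o(t)}$, they are $z=y+p_G(y'-y)$ and $z'=y+p_E(y'-y)$.

Split $\mathcal R$ into a bounded number of classes, according to the four labels $\ell^\pm(x),\ell^\pm(x')$ and the chart used at time $t$. Within one class the four foliations at time $t$ are fixed. We claim three facts about the Borel map $\Xi(y,y')=(z,z')$ on a class.

First, $\Xi$ is injective. Suppose that $(\tilde y,\tilde y')$ has the same image. Then $\tilde y$ is joined to $z$ in a leaf of $\mathcal G_q^-$, and to $z'$ in a leaf of $\mathcal G_q^+$, by paths of length at most $\rho e^{o(t)}\ll r_q$. So $\tilde y\in D^-(x)\cap D^+(x)=\{y\}$. Likewise $\tilde y'=y'$.

Second, the Jacobian of $\Xi$ is $1+o(1)$. Let $\pi^\pm,\pi'^\pm$ be the maps $\pi_\ell$ of the four labels, transported to time $t$. Then
\[
\big(\pi^-(y),\pi^+(y),\pi'^-(y'),\pi'^+(y')\big)=\big(\pi^-(z),\pi^+(z'),\pi'^-(z'),\pi'^+(z)\big).
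\]
Each side is a local $C^1$ diffeomorphism into $\R^{2d}$. So the class is a countable union of Borel sets on each of which $\Xi$ is the restriction of a $C^1$ diffeomorphism. The flow preserves volume, so the Jacobian of $(\pi^-,\pi^+)$ is $|\xi^-\wedge\xi^+|$, where we drop the index $q$. The Jacobian of $\Xi$ is therefore
\[
\frac{|\xi^-\wedge\xi^+|(y)\ |\xi'^-\wedge\xi'^+|(y')}{|\xi^-\wedge\xi'^+|(z)\ |\xi'^-\wedge\xi^+|(z')}.
\]
Let $\vartheta\ge e^{-o(t)}$ be the norm of the wedge product of the unit multivectors of $G_q$ and $E_q$. Each of the four terms equals $(1+o(1))\vartheta$ times the product of the norms of its two factors. These norms cancel by \eqref{eq:xi}.

Third, $z'$ lies in a set of volume $C\rho^d$ determined by $z$. Let $R_z$ be the linear map that equals $1$ on $T_z\mathcal G'^+_q$ and $-1$ on $T_z\mathcal G_q^-$. It depends only on $z$ and the class, and $|\det R_z|=1$. It differs from $p_E-p_G$ by at most $e^{-\gamma\delta t+o(t)}$. Since $(p_E-p_G)^2=1$, the formulas for $z$ and $z'$ give $|R_z(z'-z)|\le C\rho$.

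Together these facts show that, for every Borel set $Y$,
\begin{equation}\label{eq:dens}
(m\otimes m)\{(x,x')\in\mathcal R:\ z\in Y\}\le C\rho^dm(Y).
\end{equation}

\smallskip
\emph{Step 4. Removing the horizon.}
Put $x''=\phi_t^{-1}z$, and let $\mu_n$ be the image of $\rho^{-d}(m\otimes m)|_{\mathcal R}$ under $(x,x')\mapsto(x,x',x'')$. It satisfies (1), and it satisfies (2) by \eqref{eq:dens}. It is carried by the closed set where $\dist(x,x'')\le r_0=e^{-\gamma t}$ and $\dist(x'_j,x''_j)\le r_j$ for $q\le j\le n$.

Let $\mu$ be a weak limit point of $\mu_n$ as $n\to\infty$. It has the same properties, now for all $j\ge q$. For $\tau\in[t_j,t_{j+1}]$, \eqref{eq:flow} and \eqref{eq:delta} then give
\[
\dist(\phi_\tau x',\phi_\tau x'')\le e^{2Ls_j}r_j\le e^{-(\chi+\gamma/2)\tau}.
\]
This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MET}]
Since $P_\chi$ is a conditional expectation, bounded functions are dense in $X_\chi$ and in $X_\chi^\perp$. So we may assume $|f|\le1$. Write $f_t=U(t)f$.

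Let $f\in X_\chi$. Apply Proposition \ref{prop:couple} with $\chi+3\gamma<\chi'$. All three one-point marginals of $\mu$ are at most $Cm$. Hence $f(x')=f(x'')$ holds $\mu$-almost everywhere. Approximating $f$ in $L^2$ by continuous functions, we also see that $\int|f(x)-f(x'')|^2d\mu\to0$ as $t\to\infty$. The pairs outside $\phi_t\Gamma\times\phi_t\Gamma$ contribute at most $C\eps$ to the next integral, so
\[
\rho^{-d}\iint_{\dist(y,y')\le\rho}|f_t(y)-f_t(y')|^2\,dm\,dm\le C\eps+o(1).
\]
A mollification $g$ of $f_t$ at scale $\rho$ therefore satisfies $\|f_t-g\|^2\le C\eps+o(1)$ and $\|\nabla g\|\le C/\rho$. Thus
\[
\|(1-\Pi_{e^{\chi't}})f_t\|\le C\sqrt\eps+o(1)+Ce^{-\chi't}/\rho .
\]
Letting $t\to\infty$ and then $\eps\to0$ gives \eqref{eq:low}.

Now let $f\perp X_\chi$. Put $N=e^{\chi t}$ and $g_t=(e^{\Delta/N^2}f_t)\circ\phi_t$. Then $|g_t|\le1$ and
\[
\|\Pi_Nf_t\|^2\le e\,\langle e^{\Delta/N^2}f_t,f_t\rangle=e\,\langle g_t,f\rangle .
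\]
The function $e^{\Delta/N^2}f_t$ has Lipschitz constant at most $CN$. So $g_t(x)-g_t(y)\to0$ whenever $y\in W_\chi(x)$. By Mazur's lemma, any weak limit point of $g_t$ is the almost everywhere limit of convex combinations of the $g_t$ with $t\to\infty$. It therefore belongs to $X_\chi$. Hence $\langle g_t,f\rangle\to0$, which proves \eqref{eq:high}.
\end{proof}

\section{Diffusion on the logarithmic time-scale}

We compare $S_\nu$ with $U$ in two ways. The first comparison covers long times, as long as the inviscid solution stays at low frequencies. Put $J_\sigma=(1-\sigma\Delta)^{-1}$.

\begin{lemma}\label{lem:slow}
Let $0<a<b$, $f\in L^2$ and $\eta^2=\sup_{\tau\le t}\langle(1-J_b)U(\tau)f,U(\tau)f\rangle$. Then
\[
\|S_\nu(t)f-U(t)f\|\le2\eta\Big(1+\frac1{\ln(b/a)}\int_0^t\|\nabla u\|_{L^\infty}d\tau\Big)+\frac{\nu t}a\|f\| .
\]
\end{lemma}

\begin{proof}
Let $g_i=J_\sigma f_i$ for $i=1,2$. Since $u$ is divergence free,
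\begin{align*}
\langle[u\cdot\nabla,J_\sigma]f_1,f_2\rangle&=-\sigma\langle u\cdot\nabla g_1,\Delta g_2\rangle-\sigma\langle\Delta g_1,u\cdot\nabla g_2\rangle\\
&=\sigma\int_M(\nabla u+\nabla u^T)(\nabla g_1,\nabla g_2)\,dm .
\end{align*}
By the spectral theorem, $\int_a^b\|\nabla J_\sigma f_i\|^2d\sigma=\langle(J_a-J_b)f_i,f_i\rangle$. Define
\[
K=\frac1{\ln(b/a)}\int_a^bJ_\sigma\frac{d\sigma}\sigma .
\]
The Cauchy--Schwarz inequality gives
\[
\|[u\cdot\nabla,K]f_1\|\le\frac{2\|\nabla u\|_{L^\infty}}{\ln(b/a)}\langle(1-J_b)f_1,f_1\rangle^{1/2}.
\]
Also $0\le1-K\le1-J_b\le1$ and $\|\Delta K\|\le1/a$. So $g(\tau)=KU(\tau)f$ is within $\eta$ of $U(\tau)f$, and
\[
(\partial_\tau+u\cdot\nabla-\nu\Delta)g=[u\cdot\nabla,K]U(\tau)f-\nu\Delta KU(\tau)f .
\]
Since $S_\nu$ is a contraction, Duhamel's formula gives the lemma.
\end{proof}

The second comparison covers all frequencies, on a window whose length may be a small multiple of $|\ln\nu|$. Put $c_0=\alpha/100$.

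\begin{lemma}\label{lem:window}
Let $\nu$ be small and $1\le t-s\le\nu^{-c_0}$. Suppose that $\|\phi_{\tau,t}^{\pm1}\|_{C^{1,\alpha}}\le\nu^{-c_0}$ for $\tau\in[s,t]$, and put $\Theta=\sup_{t-1\le\tau\le t}\|D\phi_{\tau,t}^{-1}\|_{L^\infty}$. Write $S=S_\nu(t,s)$ and $U=U(t,s)$. Then for $\|g\|\le1$ and $N>0$,
\begin{align}
\|Sg\|&\le\|\Pi_NUg\|+\frac{2\Theta}{N\sqrt\nu}+\nu^{\alpha/8},\label{eq:kill}\\
\|Sg-Ug\|&\le\sqrt3\,\big(\|g\|^2-\|Sg\|^2\big)^{1/2}+C\nu^{\alpha/16}.\label{eq:close}
\end{align}
\end{lemma}

\begin{proof}
The function $w^0(\tau)=U(t,\tau)S_\nu(\tau,s)g$ satisfies $w^0(s)=Ug$, $w^0(t)=Sg$ and
\[
\partial_\tau w^0=\nu\dv(a^0_\tau\nabla w^0),\qquad a^0_\tau=(D\phi_{\tau,t}D\phi_{\tau,t}^T)\circ\phi_{\tau,t}^{-1}.
\]
With $B=\nu^{-4c_0}$ we have $\|a^0_\tau\|_{C^\alpha}\le B$ and $a_\tau^0\ge1/B$. Let $a_\tau$ be a mollification of $a_\tau^0$ at scale $l=\nu^{1/4}$. Then $|a_\tau-a^0_\tau|\le CBl^\alpha$, $|\nabla a_\tau|\le CB/l$ and $a_\tau\ge a^0_\tau/2$. Let $w$ solve $\partial_\tau w=\nu\dv(a_\tau\nabla w)$ with $w(s)=Ug$. The energy estimate for the difference reads
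\[
\frac d{d\tau}\|w-w^0\|^2\le CB^4l^{2\alpha}\,\nu\langle a^0_\tau\nabla w^0,\nabla w^0\rangle .
\]
Hence $\|w(t)-Sg\|\le CB^2l^\alpha\le\nu^{\alpha/8}$, and it suffices to study $w$.

Let $b$ be the identity or one of the $a_\sigma$, and put $Q_b(w)=\langle b\nabla w,\nabla w\rangle$. We claim that
\begin{equation}\label{eq:mono}
Q_b(w(\tau'))\le2Q_b(w(\tau)),\qquad s\le\tau\le\tau'\le t .
\end{equation}
Indeed, $\frac d{d\tau}Q_b(w)=-2\nu\langle\dv Y,\dv Z\rangle$ with $Y=a_\tau\nabla w$ and $Z=b\nabla w$. Integrating by parts twice,
\[
\langle\dv Y,\dv Z\rangle=\int_M\big({\rm tr}(\nabla Y\,\nabla Z)+{\rm Ric}(Y,Z)\big)\,dm .
\]
The leading term of the integrand is ${\rm tr}(a_\tau\nabla^2w\,b\,\nabla^2w)\ge(2B)^{-2}|\nabla^2w|^2$. The other terms are bounded by $CB^2(l^{-1}|\nabla w||\nabla^2w|+l^{-2}|\nabla w|^2)$. Therefore $\frac d{d\tau}Q_b(w)\le C\nu B^7l^{-2}Q_b(w)$. Since $t-s\le B$ and $\nu B^8l^{-2}\to0$, the claim follows.

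The adjoint of the map $w(s)\mapsto w(t)$ is obtained by running the coefficients $a_\tau$ in reverse order, so \eqref{eq:mono} applies to it as well. During its first unit of time we have $a_\tau\ge\Theta^{-2}/2$. By the energy identity, an adjoint solution $v$ with datum of norm one has $\|\nabla v\|^2\le\Theta^2/\nu$ at some moment of that interval. By \eqref{eq:mono}, its final value has $\|\nabla v\|^2\le2\Theta^2/\nu$, and so $\|(1-\Pi_N)v\|\le2\Theta/(N\sqrt\nu)$. Duality gives \eqref{eq:kill}.

Finally let $\mathcal D=\|w(s)\|^2-\|w(t)\|^2=2\nu\int_s^tQ_{a_\tau}(w(\tau))\,d\tau$. By \eqref{eq:mono} with $b=a_\tau$,
\[
|\langle w(s)-w(t),w(t)\rangle|\le\nu\int_s^tQ_{a_\tau}(w(\tau))^{1/2}Q_{a_\tau}(w(t))^{1/2}d\tau\le\mathcal D/\sqrt2 .
\]
So $\|w(s)-w(t)\|^2=\mathcal D-2\langle w(s)-w(t),w(t)\rangle\le3\mathcal D$, which gives \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
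By the spectral theorem for $\Lambda$, linearity and density, it is enough to treat two cases.

\emph{Case 1: $f\in X_{\chi_1}$ with $2\kappa\chi_1<1$.} Choose $\chi'>\chi_1$ and $\beta_1,\beta_2$ with $2\kappa\chi'<\beta_1<\beta_2<1$. We apply Lemma \ref{lem:slow} with $b=\nu^{\beta_1}$ and $a=\nu^{\beta_2}$. For $N=e^{\chi't_\nu}$ we have
\[
\eta^2\le bN^2\|f\|^2+\sup_{\tau\le t_\nu}\|(1-\Pi_N)U(\tau)f\|^2 .
\]
The first term tends to zero. So does the second: use \eqref{eq:low} for $\tau\ge\tau_0$ with $\tau_0$ large, and the compactness of $\{U(\tau)f:\tau\le\tau_0\}$ for the remaining times. By (H1) the factor multiplying $\eta$ in Lemma \ref{lem:slow} is bounded, and $\nu t_\nu/a\to0$. Hence $S_\nu(t_\nu)f-U(t_\nu)f\to0$.

\emph{Case 2: $f\in X_{\chi_2}\cap X_{\chi_1}^\perp$ and $\|f\|=1$, where $\chi<\chi_1<\chi_2$ and $L(1/\chi_1-1/\chi_2)<c_0$.} Choose
\[
0<\kappa'<\frac1{2\chi_2}<\frac1{2\chi_1}<\kappa''<\kappa\qquad\text{with}\qquad L(\kappa''-\kappa')<c_0,
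\]
and put $t'=\kappa'|\ln\nu|$, $t''=\kappa''|\ln\nu|$. By Case 1, $S_\nu(t')f-U(t')f\to0$. By \eqref{eq:flow}, Lemma \ref{lem:window} applies on $[t',t'']$ with $\Theta=\nu^{-o(1)}$. Take $g=U(t')f$ and $N=e^{\chi_1t''}=\nu^{-\chi_1\kappa''}$ in \eqref{eq:kill}. Since $\chi_1\kappa''>1/2$,
\[
\|S_\nu(t_\nu)f\|\le\|S_\nu(t'')f\|\le\|\Pi_{e^{\chi_1t''}}U(t'')f\|+o(1).
\]
The right side tends to zero by \eqref{eq:high}.
\end{proof}

\section{Relaxation enhancement at the optimal rate}

We first show that the spaces $X_\chi$ change only at the Lyapunov exponents. For diffeomorphisms this is part of stable manifold theory \cite{Ru}.

\begin{lemma}\label{lem:rates}
Let $x$ be regular and $y\in W_0(x)$, $y\ne x$. Then the number $-\beta=\limsup t^{-1}\ln\dist(\phi_tx,\phi_ty)$ is one of the $\lambda_i(x)$. If $y$ is also regular, then $\lambda_i(y)=\lambda_i(x)$ for all $i$.
\end{lemma}

\begin{proof}
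By \eqref{eq:flow}, $0<\beta\le L$ and $|\lambda_i|\le L$. Let $t_j=(1+\delta)^j$, $s_j=\delta t_j$, and let $F_j,x_j,y_j,A_j$ be defined from these times as in Section 2. For small $\delta$ and large $j$, we have $\|DF_j-A_j\|\le e^{-3Ls_j}$ on the segment from $x_j$ to $y_j$. By \eqref{eq:frame}, the singular values of $A_j$ are $e^{(\lambda_i(x)+o(1))s_j}$. This gives the second claim.

Suppose that no exponent of $x$ lies within $2\gamma$ of $-\beta$, where $0<\gamma\le L/2$. Write $y_j-x_j=e_j+g_j$, where $e_j$ and $g_j$ lie in the spans of the columns of $\mathsf C_{t_j}$ with exponents below and above $-\beta$. With $h_j=\max(|e_j|,|g_j|)$, for large $j$ we have
\[
|e_{j+1}|\le e^{-(\beta+\gamma)s_j}h_j,\qquad\text{and}\qquad|g_{j+1}|\ge e^{-(\beta-\gamma)s_j}h_j\quad\text{if }h_j=|g_j| .
\]
If $h_j=|g_j|$ for one large $j$, this persists, and the upper limit is at least $-\beta+\gamma$. Otherwise it is at most $-\beta-\gamma+CL\delta$. For small $\delta$ both alternatives contradict the definition of $\beta$.
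\end{proof}

In the rest of this section $u$ is steady or periodic, and $T=\phi_1$. The \emph{Pinsker algebra} of $T$ consists of the sets $A$ for which the partition $\{A,A^c\}$ has entropy rate zero. It is trivial exactly when $T$ has the Kolmogorov property. We use the following classical fact \cite{Ro}. If finite partitions $\mathcal Q_k$ increase and generate the Borel sets, then the Pinsker algebra is generated by the tails $\bigcap_n\bigvee_{j\ge n}T^{-j}\mathcal Q_k$, $k\ge1$.

The next lemma goes back to \cite{Pe,LY}. Theorem \ref{thm:MET} gives a short proof.

\begin{lemma}\label{lem:pinsker}
$X_0$ is the $L^2$ space of the Pinsker algebra of $T$.
\end{lemma}

\begin{proof}
Take the $\mathcal Q_k$ with piecewise smooth boundaries. By the Borel--Cantelli lemma, almost every $x$ has $\dist(T^jx,\partial\mathcal Q_k)\ge j^{-2}$ for large $j$. The itinerary of any $y\in W_0(x)$ then eventually agrees with that of $x$. So functions measurable for a tail lie in $X_0$, and hence so do all functions measurable for the Pinsker algebra.

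Conversely let $\mathbf 1_A\in X_0$, $\mathcal A=\{A,A^c\}$ and $\chi'>0$. Let $\mathcal Q$ be the Voronoi partition of a maximal $e^{-2\chi'n}$-separated set. For $j\le n$, Poincar\'e's inequality shows that $\mathbf 1_{T^jA}$ is within
\[
\|(1-\Pi_{e^{\chi'j}})U(j)\mathbf 1_A\|+Ce^{-\chi'n}
\]
of a $\mathcal Q$-measurable function. By \eqref{eq:low}, the conditional entropy $H(T^j\mathcal A\,|\,\mathcal Q)$ tends to zero as $j\to\infty$, uniformly in $n\ge j$. Hence
\[
H\Big(\bigvee_{j=1}^nT^j\mathcal A\Big)\le H(\mathcal Q)+o(n)\le2d\chi'n+o(n).
\]
Since $\chi'$ is arbitrary, $\mathcal A$ has entropy rate zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
If (d) fails, Lemma \ref{lem:pinsker} gives $f\in X_0\cap L^2_0$ with $\|f\|=1$. By Theorem \ref{thm:main}, $\|S_\nu(\kappa|\ln\nu|)f\|\to1$ for every $\kappa>0$, so (a) and (b) fail. By \eqref{eq:low}, (c) fails too.

If (d) holds, then $X_0$ consists of the constants. The map $T$ is ergodic, so the exponents are constant. At least one of them is negative, since otherwise $X_0=L^2$ by Lemma \ref{lem:rates}. Let $-\lambda_*$ be the largest negative exponent. By Lemma \ref{lem:rates}, $X_\chi=X_0$ for $\chi<\lambda_*$. Now \eqref{eq: high} in the form \eqref{eq:high} gives (c) for every $\chi\in(0,\lambda_*)$. Theorem \ref{thm:main} gives (b), and hence (a), for every $\kappa>1/(2\lambda_*)$.
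\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:res}]
If $\Psi(H_\nu)\ge c/|\ln\nu|$ along a sequence $\nu\to0$, then \eqref{eq:wei} gives $\|S_\nu(\kappa|\ln\nu|)f\|\le e^{\pi/2-c\kappa}\|f\|$ for $f\in L_0^2$ along that sequence. So (a) holds, hence (d), and $\Lambda\ge\lambda_*$ on $L^2_0$. If the bound holds for all small $\nu$, dominated convergence and Theorem \ref{thm:main} give
\[
\int_0^\infty\|S_\nu(\kappa|\ln\nu|)f\|^2d\kappa\to\int_0^\infty\|P_{1/(2\kappa)}f\|^2d\kappa=\frac12\langle\Lambda^{-1}f,f\rangle .\qedhere
\]
\end{proof}

\section{Uniform dissipation for time-periodic flows}

We need the following consequence of Pesin's stable manifold and absolute continuity theorems; see \cite{Pe} and \cite[Chapters 8 and 9]{BP}. Let $T$ be a volume preserving $C^{1,\alpha}$ diffeomorphism whose exponents are nonzero almost everywhere. Let $W^s(x)$ and $W^u(x)$ be the sets of points whose forward, respectively backward, orbits approach that of $x$ exponentially fast. Then $M$ is, up to a null set, a countable union of sets $M_i$ of positive measure with this property: for every $\Omega$ of full measure,
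\begin{equation}\label{eq:pesin}
W^s(x)\cap W^u(y)\cap\Omega\ne\emptyset\qquad\text{for almost every }(x,y)\in M_i\times M_i .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:unif}]
Let $T=\phi_1$. We saw in Section 4 that its exponents are constant and that one is negative. So for $d=2$ both are nonzero. By interpolation with the contraction property on $L^2$, it is enough to treat $p=\infty$.

Put $\tau=\lfloor c_0|\ln\nu|/(2L)\rfloor$. By periodicity, Lemma \ref{lem:window} applies for small $\nu$ to every interval of length $\tau$ with integer endpoints. Suppose that \eqref{eq:unif} fails for some $\eps$ and every $\kappa$. Then for each $n$ there are arbitrarily small $\nu$ and solutions $\theta$ of \eqref{eq:ad} with mean zero such that
\[
|\theta|\le1,\qquad\|\theta(1+2n^6\tau)\|\ge\eps .
\]
Divide $[1,1+2n^6\tau]$ into $n^5$ intervals of length $2n\tau$. On one of them, say $[t_n-n\tau,t_n+n\tau]$, the energy $\|\theta\|^2$ drops by at most $n^{-5}$. Put $f_n=\theta(t_n)$. We sum \eqref{eq:close} over $n$ consecutive windows and use the Cauchy--Schwarz inequality. If $\nu=\nu_n$ is small enough, we get
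\[
\|f_n-\theta(t_n\pm n\tau)\circ T^{\pm n\tau}\|\le Cn^{-2}.
\]

The energy identity and the inequality $\frac d{dt}\|\nabla\theta\|^2\le2\|\nabla u\|_{L^\infty}\|\nabla\theta\|^2$ give $\|\nabla\theta(t)\|\le C\nu^{-1/2}$ for $t\ge1$. So $g_n^\pm=e^{\nu^2\Delta}\theta(t_n\pm n\tau)$ is within $C\nu^{1/2}$ of $\theta(t_n\pm n\tau)$ in $L^2$, and it has Lipschitz constant at most $C/\nu=e^{o(n\tau)}$. The errors are summable in $n$. Hence $f_n-g_n^\pm\circ T^{\pm n\tau}\to0$ on a set $\Omega$ of full measure, and
\begin{equation}\label{eq:asy}
f_n(x)-f_n(y)\to0\qquad\text{if }x,y\in\Omega,\quad y\in W^s(x)\cup W^u(x).
\end{equation}

By \eqref{eq:pesin}, $f_n(x)-f_n(y)\to0$ for almost all $(x,y)\in M_i\times M_i$. Pass to a subsequence along which the mean of $f_n$ over each $M_i$ converges. Then $f_n$ converges almost everywhere to a function $f$ with mean zero and $\|f\|\ge\eps$. By \eqref{eq:asy}, $f\in X_0$. This contradicts Lemma \ref{lem:pinsker} and proves \eqref{eq:unif}.

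For the last assertion we use Katok's $C^\infty$ area preserving Bernoulli diffeomorphism of $\T^2$ \cite{Ka}, which has the Kolmogorov property. It is transplanted from a map of the disc that fixes the boundary, so it is homotopic to the identity. It is therefore smoothly isotopic to the identity, and by Moser's theorem the isotopy can be taken area preserving; see also \cite{HPT}. Reparametrize the isotopy to be constant near its ends, and extend its velocity field periodically in time.
\end{proof}

\section{Batchelor's time}

\begin{proof}[Proof of Theorem \ref{thm:Bat}]
In case (i) the exponents are $-\lambda$ and $\lambda$. In case (ii) they are $-\lambda,0,\lambda$. Indeed, where $u\neq0$ the vector $u$ has exponent zero almost everywhere by recurrence, and $\nabla u=0$ almost everywhere on $\{u=0\}$. In both cases Lemma \ref{lem:rates} shows that $\lambda\in X_0$. It also shows that, for almost every $x$, the set $W_\chi(x)$ is $\{x\}$ if $\lambda(x)\le\chi$ and $W_0(x)$ otherwise. Hence
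\[
P_\chi f=\mathbf 1_{\{\lambda\le\chi\}}f+\mathbf 1_{\{\lambda>\chi\}}P_0f .
\]
This means $\Lambda=\lambda(1-P_0)$, and \eqref{eq:profile} follows from Theorem \ref{thm:main}.

In case (iii), Lemma \ref{lem:rates} shows that the spectrum of $\Lambda$ lies in the finite set $\{0,-\lambda_1,\dots,-\lambda_d\}$. Fix $\chi\in(0,\lambda)$ in this set and a nonrandom $f$ with $|f|\le1$. Let $f^\chi$ be the component of $f$ in $\ker(\Lambda-\chi)$. It is a difference of two conditional expectations, so $|f^\chi|\le2$. By separability, it suffices to show that $f^\chi=0$ almost surely.

Choose first $\delta$ and then $\eps$ small, and put
\[
g_n=(\Pi_{e^{(\chi+\eps)n}}-\Pi_{e^{(\chi-\eps)n}})U(n)f .
\]
This function depends only on $u|_{[0,n)}$. By Theorem \ref{thm:MET}, $\|g_n-U(n)f^\chi\|\to0$ almost surely. On the other hand, $V_n(y)=D\phi_nV(\phi_n^{-1}y)$ depends only on $u|_{[n,\infty)}$, and it has the same law as $V(y)$.

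Write $\T^d=\R^d/\mathbb Z^d$. Take $\varphi\in C_c^\infty(\R^d)$ with $L^2$ norm one, and set
\[
l=e^{-\chi n/2},\qquad\varphi_y=l^{-d/2}\varphi((\cdot-y)/l),\qquad N=e^{(\chi-2\eps)n}.
\]
Then $\int\|\varphi_yg\|^2dy=\|g\|^2$ for all $g\in L^2$ and large $n$. Define
\[
I_n(y)=\sum_{k\in2\pi\mathbb Z^d}\frac{|{\rm proj}_{V_n(y)}k|^2}{|k|^2+N^2}\,|\widehat{\varphi_yg_n}(k)|^2 .
\]

We first bound $I_n$ from above. Let $n'=\lfloor(1+\delta)n\rfloor$ and $F=\phi_{n,n'}$, so that $\|g_n-g_{n'}\circ F\|\to0$. By \eqref{eq:frame}, the set $Y_n$ of points $y$ with $\|DF(y)|_{V_n(y)}\|\le e^{-(\lambda-\eps)\delta n}$ has measure tending to one. For $y\in Y_n$ and small $\delta$, \eqref{eq:flow} shows that twice this bound holds for $DF(z)|_{V_n(y)}$ at every $z$ in the support of $\varphi_y$. Now
\[
I_n(y)^{1/2}\le\|\varphi_y(g_n-g_{n'}\circ F)\|+N^{-1}\|{\rm proj}_{V_n(y)}\nabla(\varphi_y\,g_{n'}\circ F)\| .
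\]
Therefore
\[
\int_{Y_n}I_n\,dy\le o(1)+CN^{-2}\big(l^{-2}+e^{2(\chi+\eps)(1+\delta)n-2(\lambda-\eps)\delta n}\big),
\]
which tends to zero if $\eps$ is small compared with $\chi$ and $\delta(\lambda-\chi)$. The complement of $Y_n$ contributes $o(1)$, because $\|\varphi_yU(n)f^\chi\|\le2$. Since $\int I_n\,dy\le1$, we obtain $\E\int I_n\,dy\to0$.

We next bound $I_n$ from below. By hypothesis, $\omega(y)=\min_{|k|=1}\E|{\rm proj}_{V(y)}k|^2$ is positive almost everywhere. The frequencies of $g_n$ are much larger than $N+1/l$, so $\int\|\Pi_N(\varphi_yg_n)\|^2dy\to0$. Since $g_n$ and $V_n$ are independent,
\[
\E\int I_n\,dy\ge\frac12\,\E\int\omega(y)\|\varphi_yU(n)f^\chi\|^2dy-o(1).
\]
So the last expectation tends to zero. Splitting the integral at the level $\omega=\eta$ gives $\E\|f^\chi\|^2\le4m\{\omega<\eta\}$ for every $\eta>0$. Hence $f^\chi=0$ almost surely.
\end{proof}

\end{document}
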